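\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\usepackage[a4paper,left=2.7cm,right=2.7cm,bottom=3.2cm,top=3cm]{geometry}

\newcommand{\G}{\textup{G}}
\newcommand{\U}{\textup{U}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\PU}{\textup{PU}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\End}{\textup{End}}
\newcommand{\Hom}{\textup{Hom}}
\newcommand{\Ext}{\textup{Ext}}
\newcommand{\vol}{\textup{vol}}
\newcommand{\ch}{\textup{ch}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand*\diff{\mathop{}\!\textup{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
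\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\res}{\mathbin{\llcorner}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{introcorollary}[introtheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Wall-crossing for $\G_2$-instantons over a compact manifold with holonomy $\G_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

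\begin{document}
\maketitle

\begin{abstract}
We exhibit a path of metrics with holonomy $\G_2$ on a compact simply connected 7-manifold, together with a $\U(3)$-bundle, such that the moduli space of $\G_2$-instantons is a single irreducible and unobstructed point at one end of the path and is empty at the other. The same holds for Tian's compactification: at neither end is there a reducible instanton, a singular instanton, or a pair consisting of an instanton of lower charge and an associative cycle. Hence, for the structure group $\U(3)$, the count of $\G_2$-instantons proposed by Donaldson and Thomas is not deformation invariant, even modulo 2, and no counter-terms of the kind proposed by Donaldson and Segal can make it so. The proof determines the entire compactified moduli space for a class of bundles over resolutions of K3-fibred $\G_2$-orbifolds.
\end{abstract}

\section{Introduction}

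Let $(Y,\phi)$ be a compact $\G_2$-manifold and $\psi=*\phi$. The $\G_2$-instanton equation
\[ F_A\wedge\psi=0 \]
has index zero modulo gauge. This led Donaldson and Thomas \cite{DT98} to suggest that a signed count of its solutions on a bundle $E\to Y$ might be unchanged under deformations of $\phi$, in analogy with the Casson invariant. Donaldson and Segal \cite[Section~6]{DS11} pointed out that bubbling along associative submanifolds should make this count jump. They proposed to correct it to
\begin{equation}\label{eq:DS}
n(E,\phi)=\sum_{[A]}\operatorname{sign}(A)+\sum_{([B],P)} w(B,P;\phi).
\end{equation}
The second sum runs over instantons $B$ of lower charge and associative cycles $P$ which carry the missing charge. The search for suitable weights $w$ has motivated much of the later work in the subject (cf.~\cite{Wal17,HW15,DW19}), while Joyce \cite[Section~8.4]{Joy18} has given heuristic reasons to doubt that they exist.

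To test such a proposal one needs a bundle on which \emph{all} instantons are known. The available gluing constructions, including the 1-parameter family found by Gutwein \cite{Gut25}, produce some points of a moduli space but do not exclude others. In this article we determine entire moduli spaces, and find that for $\U(3)$ no choice of weights turns \eqref{eq:DS} into an invariant.

\textbf{The manifolds:} Let $S$ be a hyperk\"ahler K3 surface with two non-symplectic involutions $\tau_+,\tau_-$ which are holomorphic for orthogonal complex structures (Assumption~\ref{ass:K3}). They define a compact $\G_2$-orbifold $Y_0=(\RR\times T^2\times S)/D_\infty$. Its singular strata are products $Q_j=S^1\times C_j$, where $C_j$ is a fixed curve of one of the involutions. Inserting Eguchi--Hanson spaces of size $\varepsilon$ along the $Q_j$ gives a Kummer-type resolution $Y$, as in \cite{JK21}. The same manifold is a twisted connected sum of two of the building blocks of Kovalev and Lee \cite{KL11}, with a neck of length $2T$. We use both descriptions, and write $\phi_{\varepsilon,T}$ for the torsion-free $\G_2$-structure.

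\textbf{Summary of results:} Denote by $\Mbar(E,\phi)$ the set of ideal instantons of type $E$ (Definition~\ref{def:ideal}). It contains the smooth instantons, reducible or not, on all bundles with the same rank, $c_1$ and $c_2$ as $E$. It also contains all pairs $([B],P)$ in \eqref{eq:DS}, where both $B$ and $P$ may be singular. Our main result is the following.

\begin{introtheorem}[Section~\ref{sec:example}]\label{thm:A}
There exist a compact simply connected 7-manifold $Y$, a continuous path $(\phi_s)_{s\in[-1,1]}$ of torsion-free $\G_2$-structures on $Y$ with holonomy $\G_2$, and a Hermitian vector bundle $E\to Y$ of rank three such that
\begin{enumerate}
\item $\Mbar(E,\phi_1)$ consists of exactly one point, which is a smooth, irreducible and unobstructed $\G_2$-instanton on $E$;
\item $\Mbar(E,\phi_{-1})$ is empty.
\end{enumerate}
\end{introtheorem}

Any sum over reducible, singular or bubbled configurations is therefore empty at both ends of the path. This gives:

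\begin{introcorollary}
For this bundle, $n(E,\phi_1)=\pm1$ and $n(E,\phi_{-1})=0$, whatever signs and weights are used in \eqref{eq:DS}. This remains true if arbitrary further terms are added for reducible or singular ideal instantons of type $E$.
\end{introcorollary}

Theorem~\ref{thm:A} follows from a general computation. We call an irreducible anti-self-dual $\U(3)$-connection $V$ over $S$ \emph{spherical} if it is infinitesimally rigid. If $c_1(V)$ is invariant under $\tau_\pm$, then $V$ descends to $Y_0$, and along each $Q_j$ its isotropy is either scalar or not.

\begin{introtheorem}[Theorem~\ref{thm:moduli}]\label{thm:C}
Let $V$ be a spherical instanton with invariant first Chern class. The following hold if $\varepsilon$ is small and $T$ is large in terms of $\varepsilon$.
\begin{enumerate}
\item For the bundle $E_V\to Y$ which resolves $V$, the space $\Mbar(E_V,\phi_{\varepsilon,T})$ consists of a single smooth, irreducible and unobstructed instanton.
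\item Let $E$ resolve an equivariant bundle $V'$ with the same Chern classes as $V$. If along some $Q_j$ exactly one of $V$ and $V'$ has scalar isotropy, then $\Mbar(E,\phi_{\varepsilon,T})$ is empty.
\end{enumerate}
\end{introtheorem}

In our example the K\"ahler class of $S$ crosses a wall on which $V$ becomes reducible. There is again a spherical instanton on the far side, but its isotropy is different. Thus the existence of $\G_2$-instantons depends on a stability condition, although every line bundle over $Y$ carries an instanton for every $\phi_s$. We make no claim about the structure groups $\SU(2)$ and $\SO(3)$, or about deformations which fix the class $[\psi]$.

\textbf{Comparison to previous work:} Instantons over compact manifolds with holonomy $\G_2$ have been constructed on orbifold resolutions in \cite{Wal13,Pla22,Gut25} and on twisted connected sums in \cite{SEW15,Wal16,MNS21}. The existence of the instanton in Theorem~\ref{thm:C} is an instance of the method of S\'a Earp and Walpuski \cite{SEW15}, which was first applied to a rigid bundle over a K3 surface in \cite{Wal16}. The new points are uniqueness and non-existence. Walpuski \cite[Section~1]{Wal13} expected that, under topological assumptions, all instantons near an orbifold limit arise by gluing, and Theorem~\ref{thm:C} confirms this in our setting. We know of no earlier description of a whole moduli space over a compact manifold with holonomy $\G_2$ which contains an irreducible, not projectively flat instanton.

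Several ingredients are adapted from elsewhere. The idea that the exceptional spheres use up all of the available energy goes back to Kronheimer's work on the Kummer surface \cite{Kro91}. That Chern--Weil theory can force instantons on a product with a circle to be invariant is well known (cf.~\cite{Wan20}). We also use Mukai's uniqueness argument \cite{Muk87} and Langton's elementary modifications \cite{Lan75}.

\textbf{Outline of the paper:} Section~\ref{sec:background} discusses ideal instantons, the manifolds $Y$ and spherical instantons. Section~\ref{sec:gluing} constructs the model instanton and shows that the holomorphic bundles underlying its two halves minimise a Chern number. Section~\ref{sec:energy} lets $\varepsilon\to0$ and shows that every ideal instanton is close to $V$ away from the exceptional set; this already gives non-existence. Section~\ref{sec:moduli} fixes $\varepsilon$ and lets $T\to\infty$, which reduces the analysis near the exceptional set to algebraic geometry. Section~\ref{sec:example} gives the example.

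\subsection{Notation}

\begin{itemize}
\item Unitary connections over 7-manifolds and complex 3-folds are regarded as $\PU(3)$-connections, and $F_A$ denotes the trace-free part of the curvature. Over a compact simply connected $\G_2$-manifold this loses nothing, since $\det E$ carries a unique instanton up to gauge and projective gauge transformations lift. We normalise $|F|^2\vol=-\frac1{8\pi^2}\tr(F\wedge *F)$.
\item We write $\Delta=c_2-\frac13c_1^2=\frac16c_1^2-\ch_2$. This class is represented by $\Delta(A)=\frac1{8\pi^2}\tr(F_A\wedge F_A)$, which over a 7-manifold we also regard as a 3-current.
\item For a 3-current $\cT$ of locally finite mass and a 3-form $\xi$, the signed measure $f\mapsto\cT(f\xi)$ is denoted by $\cT\res\xi$. Hausdorff measure is denoted by $\cH^k$.
\item The positive constants $c,C$ may change from line to line.
\end{itemize}

\section{Background}\label{sec:background}

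\subsection{Ideal $\G_2$-instantons}

\begin{definition}[cf.~\cite{Tia00}]\label{def:ideal}
Let $E$ be a Hermitian bundle of rank three over a compact $\G_2$-manifold $(Y,\phi)$. An \emph{ideal instanton of type $E$} is a pair $(A,P)$ with the following properties.
\begin{enumerate}
\item $A$ is a $\G_2$-instanton with $F_A\in L^2$ on $E'|_{Y\setminus\Sigma_A}$. Here $E'$ is any Hermitian bundle of rank three with $c_1(E')=c_1(E)$, and $\Sigma_A$ is closed with $\cH^3(\Sigma_A)<\infty$.
\item $P$ is an integer rectifiable 3-current of finite mass calibrated by $\phi$.
\item The current $\cT\coloneqq\Delta(A)+P$ is closed and Poincar\'e dual to $\Delta(E)$.
\end{enumerate}
Two pairs are identified if their currents $P$ agree and their connections are gauge equivalent outside a closed set of finite $\cH^3$-measure. The set of equivalence classes is $\Mbar(E,\phi)$. The \emph{energy measure} of $(A,P)$ is $\mu\coloneqq|F_A|^2\vol+\|P\|$.
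\end{definition}

\begin{lemma}\label{lem:identities}
For every local unit vector field $v$,
\[ \cT\res\phi=\mu,\qquad \cT\res i_v\psi=0,\qquad \cT\res(\phi-v^\flat\wedge i_v\phi)\geq2|i_vF_A|^2\vol. \]
\end{lemma}
\begin{proof}
On an associative plane the three forms take the values $1$, $0$ and $|v^\perp|^2$. For $\Delta(A)$ the first statement is the usual energy identity. The second holds because $\textup{Sym}^2\mathfrak g_2$ has no 7-dimensional summand. The third holds for $\Delta(A)$ with equality: both sides come from $\SU(3)$-invariant quadratic forms on $\mathfrak g_2=\mathfrak{su}(3)\oplus\CC^3$ which vanish on $\mathfrak{su}(3)$, so it suffices to compare them on one element.
\end{proof}

The following is Tian's compactness theorem in the form that we need. It is local and uses only that the currents $\cT_n$ are closed.

\begin{proposition}[\cite{Tia00,TT04}]\label{prop:compactness}
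Let $\phi_n\to\phi$ be torsion-free $\G_2$-structures converging in $C^\infty_{\textup{loc}}$, and let $(A_n,P_n)$ be ideal instantons whose energy measures $\mu_n$ are locally uniformly bounded. After passing to a subsequence, $\mu_n\to\mu$ and $\cT_n\to\cT$ weakly, and there is a closed set $\Sigma$ of locally finite $\cH^3$-measure such that:
\begin{enumerate}
\item the 3-dimensional density of $\mu$ is positive at each point of $\Sigma$;
\item on each compact set disjoint from $\Sigma$ and for large $n$, the current $P_n$ vanishes and the singularities of $A_n$ are removable; and $A_n$ converges off $\Sigma$, smoothly modulo gauge, to an instanton $A_\infty$.
\end{enumerate}
\end{proposition}
\begin{proof}
The energy of a fixed pair $(A,P)$ minus $\cT(\phi')$ is non-negative for every $\G_2$-structure $\phi'$, and vanishes if $(A,P)$ is an ideal instanton for $\phi'$. Moreover, $\cT(\phi')$ does not change when a closed $\phi'$ is pulled back by a flow. So ideal instantons are stationary, and their energy measures satisfy the monotonicity formula. Suppose that $r^{-3}\mu_n(B_r)$ is small. Then $P_n=0$ on $B_{r/2}$, because its density is at least one. There $A_n$ is a stationary admissible Yang--Mills connection of small energy. By \cite[Theorem~1.1]{TT04} it extends smoothly, with uniform bounds, over a smaller ball. The usual covering and patching arguments complete the proof.
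\end{proof}

\subsection{Resolving K3-fibred orbifolds}\label{subsec:manifolds}

\begin{assumption}\label{ass:K3}
$(S,\omega_+,\omega_-,\omega_3)$ is a hyperk\"ahler K3 surface with complex structures $I_+$, $I_-$ and $I_+I_-$. The maps $\tau_+,\tau_-$ are isometric involutions of $S$, each with non-empty fixed set. The involution $\tau_\pm$ preserves $\omega_\pm$ and reverses the sign of the other two K\"ahler forms.
\end{assumption}

Let $t\in\RR$ and $\theta_\pm\in\RR/2\pi\ZZ$, and put $\vol_3=\diff t\wedge\diff\theta_+\wedge\diff\theta_-$. The torsion-free $\G_2$-structure
\[ \phi_0=\vol_3+\diff\theta_+\wedge\omega_++\diff\theta_-\wedge\omega_--\diff t\wedge\omega_3 \]
on $\RR\times T^2\times S$ is invariant under the involutions
\[ \sigma_+(t,\theta_+,\theta_-,x)=(-t,\theta_+,-\theta_-,\tau_+x),\qquad \sigma_-(t,\theta_+,\theta_-,x)=(2T-t,-\theta_+,\theta_-,\tau_-x). \]
Let $Y_0$ be the quotient by the group which they generate. On $Y_0$ we regard $t$ as a function with values in $[0,2T]$. The halves $\{t\leq T\}$ and $\{t\geq T\}$ play symmetric roles. We describe the first, and drop the index $+$ when only one half is involved.

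Put $z=e^{t-i\theta_-}$. Then $\phi_0=\diff\theta\wedge\omega_0+\re\Omega$, where
\[ \omega_0=\diff\theta_-\wedge\diff t+\omega_+\quad\text{and}\quad\Omega=(\diff\theta_-+i\diff t)\wedge(\omega_-+i\omega_3) \]
define the product Calabi--Yau structure on $\CC^*\times S$. The involution $\sigma(z,x)=(1/z,\tau x)$ extends to $\PP^1\times S$, and fixes a disjoint union of smooth curves $C_j\subset\{\pm1\}\times S$. Consider
\[ \PP^1\times S\xleftarrow{\ b\ }\tilde Z\xrightarrow{\ p\ }Z=\tilde Z/\sigma, \]
where $b$ is the blow-up of these curves, with exceptional divisor $\tilde D$. The 3-fold $Z$ is smooth, and $p$ is a double cover branched along $D=p(\tilde D)$. We write $\PP_j$ for a general fibre of $D$ over $C_j$, so that $D\cdot\PP_j=-2$. Let $S_\infty\subset Z$ be the image of $\{0,\infty\}\times S$. Then $X=Z\setminus S_\infty$ is a crepant resolution of $(\CC^*\times S)/\sigma$, and $\Omega$ extends to a holomorphic volume form on $X$. There is also a holomorphic map from $Z$ to the smooth projective surface $R=S/\tau$.

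Near $C_j$ we use local holomorphic coordinates $(w,z_1,z_2)$ in which $\sigma=(w,-z_1,-z_2)$. Here $z_1$ is the flat coordinate on the cylinder, and $(w,u)=(w,z_2^2)$ are coordinates on $R$. Using a Hermitian metric on the line bundle of the branch curve in $R$, we choose a function $r$ near $C_j$ which has the local form
\[ r^2=|z_1|^2+K(w,u)|z_2|^2,\qquad K>0\text{ smooth}, \]
and agrees to leading order with the distance from $C_j$. For $\delta\leq\delta_0\ll1$ define the tubes $N_j(\delta)=S^1\times\{r<\delta\}\subset S^1\times X$. A tubular neighbourhood retraction in $R$ induces a fibration
\[ \pi_j\colon N_j(\delta)\to Q_j\coloneqq S^1\times C_j. \]
Its fibres $W_y(\delta)$ are called \emph{slices}. They are disc bundles in $T^*\PP^1$ with boundary $\RR\PP^3$.

\begin{proposition}\label{prop:metrics}
For small $\varepsilon>0$ there is a K\"ahler form $\omega_\varepsilon$ on $X$ with $\omega_\varepsilon^3=\omega_0^3$ off $D$ and the following properties.
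\begin{enumerate}
\item As $\varepsilon\to0$, we have $\omega_\varepsilon\to\omega_0$ in $C^\infty_{\textup{loc}}(X\setminus D)$ and as currents on $X$. On $\{t\geq1\}$, $\omega_\varepsilon-\omega_0=i\partial\bar\partial v_\varepsilon$ with $|\nabla^kv_\varepsilon|\leq C_k\varepsilon e^{-ct}$.
\item If $\varepsilon\leq\delta$, the Jacobian of $\pi_j$ is at most $1+C\delta$ on $N_j(\delta)$.
\end{enumerate}
The constants do not depend on $\varepsilon$. The construction can be carried out smoothly and uniformly over compact families of data as in Assumption~\ref{ass:K3}.
\end{proposition}
\begin{proof}
This is the familiar Kummer gluing for the Monge--Amp\`ere equation. We include it because we need the behaviour as $\varepsilon\to0$. Write $\textup{dd}^c=\frac i2\partial\bar\partial$.

By Taylor expansion in $z_2$, an invariant local potential of $\omega_0$ is the sum of $r^2$, a smooth function on $R$, and a smooth function on $S$ of order $|z_2|^4$. Two such remainders differ by a smooth function on $R$. A partition of unity on $R$ therefore gives $\omega_0=\omega'+\textup{dd}^c(r^2+\varrho)$ near $C_j$, where $\omega'$ is pulled back from $R$ and $\varrho=O(r^4)$. Let
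\[ U_\varepsilon=\sqrt{r^4+\varepsilon^4}+\varepsilon^2\log\frac{r^2}{\varepsilon^2+\sqrt{r^4+\varepsilon^4}} \]
be the Eguchi--Hanson potential. Let $\chi$ be a cut-off function supported in $[0,1)$ and equal to one near $0$. Define
\[ \tilde\omega=\omega_0+\textup{dd}^c\big(\chi(r/\delta_0)(U_\varepsilon-r^2)-\chi(r/\varepsilon)\varrho\big). \]
Since $r^4$ is the squared norm of a defining section of $D$ for a smooth Hermitian metric, $\tilde\omega$ extends smoothly over $D$.

Put $\rho=r+\varepsilon$, and extend $\rho$ to be constant away from the tubes. On a ball of radius comparable to $\rho$, freezing the coefficients at a point of $C_j$ turns $\tilde\omega$ into the product of $\CC$ with an Eguchi--Hanson space. This changes $\tilde\omega$ by $O(\rho)$ in scale-invariant $C^k$-norms, so $\tilde\omega$ is K\"ahler. The frozen form solves the volume equation exactly, and $U_\varepsilon-r^2=O(\varepsilon^4r^{-2})$ for $r\geq\varepsilon$. Hence $\tilde\omega^3/\omega_0^3-1$ is supported in the tubes and is $O(\rho\cdot\varepsilon^4\rho^{-4})$, with the corresponding bounds on derivatives.

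Let $C^{k,\alpha}_\beta$ be the weighted H\"older space of functions with $|\nabla^iv|\lesssim\rho^{\beta-i}e^{-ct}$, where $c>0$ is small. Let $\hat t$ be a smooth function which vanishes for $t\leq\frac12$ and equals $t$ for $t\geq1$. As $X$ has one cylindrical end, the Laplacian is an isomorphism
\[ C^{2,\alpha}_{-1}\oplus\RR\hat t\to C^{0,\alpha}_{-3}. \]
Its inverse is bounded uniformly in $\varepsilon$. Indeed, the coefficient of $\hat t$ is controlled by integrating over $X$. If the remaining bound failed, Schauder estimates and rescaling would produce a non-zero harmonic function of one of two kinds. It would be bounded by $\rho^{-1}$ on $\CC\times T^*\PP^1$ or $\CC\times\CC^2/\pm1$, or bounded by $\rho^{-1}e^{-ct}$ on $(\CC^*\times S)/\sigma$ or $\CC^*\times S$. Singularities of order $r^{-1}$ in real codimension four are removable. The first kind is then excluded by the Liouville theorem for Ricci-flat spaces, and the second by separation of variables.

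The error has norm $O(\varepsilon^4)$ in $C^{0,\alpha}_{-3}$, and the non-linear terms satisfy a quadratic estimate with constant $O(\varepsilon^{-3})$. The contraction principle gives a solution $\omega_\varepsilon=\tilde\omega+\textup{dd}^cv$ with $\|v\|=O(\varepsilon^4)$. In particular $|\omega_\varepsilon-\tilde\omega|=O(\varepsilon)$. The first property follows because $\textup{dd}^ct=0$ and the local potentials converge in $L^1$. The second follows by comparison with the frozen model, since the retraction has the form $w+O(u)$ and $|\diff u|=O(\rho)$.
\end{proof}

Cut off $v_\varepsilon$ over $T-2\leq t\leq T-1$, and do the same on the other half. The forms $\diff\theta_\pm\wedge\omega_{\varepsilon,\pm}+\re\Omega_\pm$ on $S^1\times X_\pm$ then fit together to a closed $\G_2$-structure $\tilde\phi_{\varepsilon,T}$ on a resolution $Y$ of $Y_0$. This is a twisted connected sum. From now on $j$ runs over the singular strata of both halves, and $N(\delta)=\bigcup_jN_j(\delta)$.

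\begin{theorem}[{\cite[Theorem~5.34]{Kov03}, \cite[Section~6]{Lan23}, \cite[Section~2]{Nor09}}]\label{thm:TCS}
For fixed $\varepsilon$ and large $T$ there is a torsion-free $\G_2$-structure $\phi_{\varepsilon,T}$ cohomologous to $\tilde\phi_{\varepsilon,T}$ with $\|\phi_{\varepsilon,T}-\tilde\phi_{\varepsilon,T}\|_{C^k}=O(e^{-cT})$ for every $k$. Over a compact family of matching pairs the threshold for $T$ can be chosen uniformly, and the resulting map to the moduli space of torsion-free $\G_2$-structures is continuous.
\end{theorem}

The orbifold fundamental group of $(\CC^*\times S)/\sigma$ is generated by two involutions with fixed points. So $X_\pm$ and $Y$ are simply connected, and $\phi_{\varepsilon,T}$ has holonomy $\G_2$ by \cite[Proposition~10.2.2]{Joy00}. We fix $T_0(\varepsilon)\geq1/\varepsilon$ such that
\begin{equation}\label{eq:T0}
T\,\|\phi_{\varepsilon,T}-\tilde\phi_{\varepsilon,T}\|_{C^k}\leq\varepsilon\qquad\text{for all }T\geq T_0(\varepsilon)\text{ and }k\leq1/\varepsilon.
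\end{equation}

\subsection{Spherical instantons over K3 surfaces}

\begin{definition}
A \emph{spherical instanton} $V$ is a Hermitian bundle of rank three over $S$ with $\Delta(V)=\frac83$, together with an irreducible unitary connection whose full curvature is anti-self-dual. We use the letter $V$ for the connection as well.
\end{definition}

For both $I_+$ and $I_-$, such a $V$ is a slope-stable holomorphic bundle of degree zero. Riemann--Roch gives $\chi(\End V)=18-6\Delta(V)=2$, and so by Serre duality
\begin{equation}\label{eq:acyclic}
H^q(S,\End_0V)=0\quad\text{for all }q.
\end{equation}
Since $S$ is simply connected, the induced $\PU(3)$-connection has trivial stabiliser.

\begin{lemma}[cf.~\cite{Muk87}]\label{lem:Mukai}
Let $V$ be spherical. Every anti-self-dual $\U(3)$-connection $\hat V$ over $S$ with $c_1(\hat V)=c_1(V)$ and $\Delta(\hat V)\leq\frac83$ is isomorphic to $V$.
\end{lemma}
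\begin{proof}
We have $\chi(V^*\otimes\hat V)=18-3\Delta(V)-3\Delta(\hat V)>0$. So there is a non-zero holomorphic map from $V$ to $\hat V$ or from $\hat V$ to $V$. It is parallel by the Bochner formula, and an isomorphism because $V$ is irreducible.
\end{proof}

In particular, if $c_1(V)$ is invariant under $\tau_\pm$, then $\tau_\pm$ lifts to an involution of $V$ preserving the connection. The lift is unique up to sign.

\section{$\G_2$-instantons from gluing data}\label{sec:gluing}

From here until the end of Section~\ref{sec:moduli} we fix a spherical instanton $V$ with invariant first Chern class, together with lifts of $\tau_\pm$.

\subsection{Gluing data and adapted bundles}

\begin{definition}\label{def:gluing}
A set of \emph{gluing data} is a Hermitian bundle $V'\to S$ with the same rank and Chern classes as $V$, with unitary involutions lifting $\tau_\pm$ and a connection invariant under both. This connection need not be anti-self-dual. Let $k_j$ be the multiplicity of the eigenvalue $-1$ of the involution along $C_j$, and put
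\[ \Theta_j(V')\coloneqq\tfrac1{12}k_j(3-k_j)\in\{0,\tfrac16\}. \]
The bundle $V'$ descends to $Y_0$. A bundle $E\to Y$ is \emph{adapted} to $V'$ if it is identified with $V'$ outside the tubes, and on each slice this identification extends to an isomorphism of $E$ with $\cO^{3-k_j}\oplus\cO(1)^{k_j}$. Here $\cO(1)$ has degree one on $\PP_j$ and is identified over $\RR\PP^3$ with the flat line bundle of holonomy $-1$.
\end{definition}

Thus $\Theta_j=0$ exactly when the isotropy is scalar. By stretching the neck we regard an adapted bundle as defined for all $T$.

The instanton $V$ is itself a set of gluing data. On each half define the holomorphic bundle
\[ \cE\coloneqq(p_*b^*V)^\sigma\to Z. \]
The anti-invariant part of $p_*\cO$ is a square root of $\cO(-D)$. Hence $\cE\cong\cO^{3-k_j}\oplus\cO(1)^{k_j}$ near each fibre of $D$. The pullbacks of $\cE_\pm$ to $S^1\times X_\pm$ both equal $V$ along the neck, and glue to a bundle $E_V\to Y$ adapted to $V$.

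\begin{lemma}\label{lem:total}
If $E$ is adapted to $V'$, then every ideal instanton of type $E$ over $(Y,\phi_{\varepsilon,T})$ has energy
\[ \mu(Y)=\tfrac83\cdot8\pi^2T+\sum_j\Theta_j(V')\vol(Q_j)+o(1), \]
where $o(1)\to0$ as $\varepsilon\to0$, uniformly in $T$.
\end{lemma}
\begin{proof}
Extend the connection of $V'$ over the tubes to a connection $A'$ on $E$, independently of $\varepsilon$ and $T$. By Lemma~\ref{lem:identities} and Proposition~\ref{prop:metrics},
\[ \mu(Y)=\int\Delta(A')\wedge\tilde\phi_{\varepsilon,T}=\int\Delta(A')\wedge\phi_0+o(1). \]
With $V'$ in place of $A'$ the last integral equals $\frac83\cdot8\pi^2T$. On the double cover of the $j$-th orbifold tube, $b_*p^*\Delta(A')-\Delta(V')$ is a closed current with compact support. It is therefore homologous to a multiple of $Q_j$, which is found by integrating over a slice. On a slice $c_1(\cO(1))^2=-\frac12$, and hence $\Delta(\cO^{3-k}\oplus\cO(1)^k)=\frac1{12}k(3-k)$.
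\end{proof}

\subsection{A Chern number inequality}

The invariant K\"ahler class $[\omega_+]$ is the pullback of a K\"ahler class on $R$. Let $\eta$ be the pullback to $Z$ of a K\"ahler form in that class. It is a closed semi-positive $(1,1)$-form with $p^*[\eta]=b^*[\omega_+]$.

\begin{proposition}\label{prop:sheaves}
Let $\cF$ be a reflexive sheaf of rank three on $Z$. Suppose that $\cF$ is isomorphic to the pullback of $V$ near $S_\infty$, and has the same degree $k_j$ as $\cE$ on each $\PP_j$. Then
\[ \Delta(\cF)\cdot[\eta]\geq\Delta(\cE)\cdot[\eta], \]
and equality implies $\cF|_X\cong\cE|_X$.
\end{proposition}
\begin{proof}
Put $\cG=(p^*\cF)(\tilde D)$ and $\cG_0=(b_*\cG)^{**}$.

\textbf{Step 1:} \emph{$\Delta(\cG_0)\cdot[\omega_+]\geq0$, with equality only if $\cG_0\cong\cN\boxtimes V$ for a line bundle $\cN\to\PP^1$.}

The direct image of $\mathcal{H}om(V,\cG_0)$ on $\PP^1$ is a line bundle $\cN$. The evaluation map $f\colon\cN\boxtimes V\to\cG_0$ is non-zero on each fibre $S_z$, and an isomorphism on the fibres near $z=0$. So $\det f$ vanishes only along fibres. We use induction on its total vanishing order. If this is zero, then $f$ is an isomorphism by reflexivity, and $\Delta(\cG_0)\cdot[\omega_+]=0$.

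Suppose that $\det f$ vanishes along $S_z$. The sheaf $\cG_0|_{S_z}$ is torsion-free of degree zero. The image of $V$ in it has rank one or two, and has positive degree because $V$ is stable. The quotient $\mathcal Q$ by the saturation of this image therefore has negative degree. The kernel $\cG_1$ of $\cG_0\to\mathcal Q$ is reflexive. It contains the image of $f$, and the vanishing order has decreased. Finally, $c_1(\cG_1)=c_1(\cG_0)-\operatorname{rk}(\mathcal Q)[S_z]$ and $\ch_2(\cG_1)\cdot[\omega_+]=\ch_2(\cG_0)\cdot[\omega_+]-\deg\mathcal Q$. Hence
\[ \Delta(\cG_0)\cdot[\omega_+]=\Delta(\cG_1)\cdot[\omega_+]-\deg\mathcal Q>0. \]

\textbf{Step 2:} \emph{The inequality.}

We have $c_1(\cG)=b^*c_1(\cG_0)+\sum m_j\tilde D_j$ with $m_j=3-k_j$. Let $\lambda_j\geq0$ be the sum of the generic lengths along $C_j$ of $R^1b_*\cG$ and $\cG_0/b_*\cG$. Since $b_*(\tilde D_j^2)=-[C_j]$ and $Rb_*\cO=\cO$, Grothendieck--Riemann--Roch gives
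\[ \ch_2(\cG_0)-\sum\lambda_j[C_j]=b_*\ch_2(\cG)+\tfrac12\sum m_j[C_j]. \]
Also $b_*c_1(\cG)^2=c_1(\cG_0)^2-\sum m_j^2[C_j]$. As $\Delta$ is unchanged by twisting with a line bundle, we obtain
\begin{equation}\label{eq:GRR}
2\Delta(\cF)\cdot[\eta]=\Delta(\cG_0)\cdot[\omega_+]+\sum_j\Big(\tfrac16k_j(3-k_j)+\lambda_j\Big)\int_{C_j}\omega_+.
\end{equation}
For $\cF=\cE$ we have $\cG_0=V$ and $\lambda_j=0$. Together with Step~1 this proves the inequality.

\textbf{Step 3:} \emph{The case of equality.}

In this case $\cG_0\cong\cN\boxtimes V$ and all $\lambda_j$ vanish. Since $R^1b_*\cG$ vanishes generically along $C_j$, the summands of $\cG|_{\PP_j}$ have degree at least $-1$. So the summands of $\cF|_{\PP_j}$ have degree at least $0$. Formula \eqref{eq:GRR} also holds with $p^*\cF^*$ in place of $\cG$, for which $m_j=k_j$. The same argument then shows that the summands of $\cF|_{\PP_j}$ have degree at most $1$.

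The sheaf $\cG_0$ is $\sigma$-equivariant, and hence so is $\cN$. Along $C_j$ the involution acts on both $\det\cG_0$ and $\det V$ by $(-1)^{k_j}$. Because the rank is odd, it acts trivially on the fibres of $\cN$ over $z=\pm1$. Thus $\cN$ descends to $\PP^1/\sigma$, and is equivariantly trivial over $\CC^*$. This gives an isomorphism $\cE\to\cF$ over $X\setminus D$ which is meromorphic along $D$.

A pole of order $m\geq1$ would give a non-zero section of $\mathcal Hom(\cE,\cF)(mD)|_{\PP_j}$. This is impossible, since all summands of that bundle have degree at most $1-2m<0$. The same applies to the inverse map. So $\cE$ and $\cF$ are isomorphic outside a subset of codimension two in $X$, and hence on $X$ by reflexivity.
\end{proof}

\subsection{Linear analysis}

A holomorphic bundle over an asymptotically cylindrical K\"ahler manifold which is asymptotic to a stable bundle has a projectively Hermitian Yang--Mills (HYM) metric, which converges exponentially to that of the limit (\cite{SE15} and \cite[Theorem~1.1]{JW18}). Let $B_\pm$ be the resulting connection on $\cE_\pm$ over $(X_\pm,\omega_\varepsilon)$. We also write $B_\pm$ for its pullback to $S^1\times X_\pm$, which is a $\G_2$-instanton. Cutting off $B_\pm-V$ near $t=T$ gives a connection $\tilde B_T$ on $E_V$.

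The linearised instanton operator acts on forms of degree zero and one with values in the trace-free adjoint bundle by
\[ L_A(\xi,a)=\big(\diff_A^*a,\ \diff_A\xi+*(\psi\wedge\diff_Aa)\big). \]
It is elliptic and formally self-adjoint. An instanton over $Y$ is \emph{irreducible and unobstructed} if $L_A$ is invertible.

\begin{lemma}\label{lem:kernel}
Neither $L_V$ over $\RR\times T^2\times S$ nor $L_{B_\pm}$ over $S^1\times X_\pm$ has a non-zero bounded element in its kernel.
\end{lemma}
\begin{proof}
For the pullback of an HYM connection, $L^2$ is identified with $-\partial_\theta^2+2(\bar\partial\bar\partial^*+\bar\partial^*\bar\partial)$ on forms of type $(0,0)$ and $(0,1)$ with values in $\End_0$ (cf.~\cite[Section~5.1]{Gut25}). Over $\RR\times T^2\times S$ this is the sum of the flat Laplacian and an operator on $S$ which is strictly positive by \eqref{eq:acyclic}. This proves the first claim.

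It follows that a bounded element of $\ker L_B$ decays exponentially. Integrating by parts shows that it is independent of $\theta$, and consists of a holomorphic section of $\End_0\cE$ and a $(0,1)$-form $\alpha$ with $\bar\partial\alpha=\bar\partial^*\alpha=0$. The section vanishes by \eqref{eq:acyclic}. Near a fibre of $D$, the bundle $\End_0\cE$ is a sum of copies of $\cO$ and $\cO(\pm1)$. Under the resolution map these have reflexive direct images and no higher direct images. Hence
\[ H^1(X,\End_0\cE)=H^1(\CC^*\times S,\End_0V)^\sigma=0, \]
and $\alpha=\bar\partial f$ for a smooth $f$. On the K3 fibres of the end, $\bar\partial$ is injective with a uniform bound. So $f$ decays exponentially as well, and $\|\alpha\|_{L^2}^2=\langle\bar\partial^*\alpha,f\rangle=0$.
\end{proof}

\begin{proposition}[cf.~\cite{SEW15}]\label{prop:gluing}
\leavevmode
\begin{enumerate}
\item There is a $\nu_0>0$ such that every instanton $V+a$ over $\RR\times T^2\times S$ with $\|a\|_{C^{1,\alpha}}\leq\nu_0$ is gauge equivalent to $V$.
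\item For fixed $\varepsilon$ and large $T$ there is an irreducible and unobstructed instanton $B_T$ on $E_V$ over $(Y,\phi_{\varepsilon,T})$. There is a $\nu_\varepsilon>0$, independent of $T$, such that every instanton within $\nu_\varepsilon$ of $\tilde B_T$ in $C^{1,\alpha}$ is gauge equivalent to $B_T$.
\end{enumerate}
\end{proposition}
\begin{proof}
For fixed $\varepsilon$ the geometry is bounded uniformly in $T$. We claim that $L_{\tilde B_T}\colon C^{1,\alpha}\to C^{0,\alpha}$ has a uniformly bounded inverse. Otherwise Schauder estimates give sections of supremum norm one whose images tend to zero. A limit based at their maximum points contradicts Lemma~\ref{lem:kernel}.

Since $F_{\tilde B_T}\wedge\psi=O(e^{-cT})$, the contraction principle gives an exponentially small solution of
\[ \diff_{\tilde B_T}^*a=0,\qquad\diff_{\tilde B_T+a}\xi+*(F_{\tilde B_T+a}\wedge\psi)=0. \]
By the Bianchi identity $B_T=\tilde B_T+a$ is an instanton, and $L_{B_T}$ is uniformly invertible. So is $\diff_{B_T}^*\diff_{B_T}$, being a diagonal block of $L_{B_T}^2$. Connections in a ball of fixed radius can therefore be put in Coulomb gauge relative to $B_T$. An instanton $B_T+a$ in this gauge satisfies $\|a\|_{C^{1,\alpha}}\leq C\|a\|_{C^{1,\alpha}}^2$, which forces $a=0$ if $a$ is small. This proves the second statement. The last part of the argument, applied to $L_V$, proves the first.
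\end{proof}

\section{Localising the energy}\label{sec:energy}

In this section $E$ is adapted to gluing data $V'$, and $\Theta_j=\Theta_j(V')$. We show that the K3 fibres and the slices account for all of the energy in Lemma~\ref{lem:total}.

There are two flat $\PU(3)$-connections over $\RR\PP^3$, with holonomy $1$ and $\operatorname{diag}(1,-1,-1)$. Of these, we call the one given by the isotropy of $V'$ along $C_j$ the \emph{expected} one.

\begin{lemma}\label{lem:slice}
For every $\nu>0$ there is a $\nu'>0$ with the following property. Let $W$ be a slice over $Q_j$, and let $A$ be a connection on $E|_W$ which is smooth outside finitely many interior points. Suppose that the curvature of $A|_{\partial W}$ has $L^2$-norm less than $\nu'$ for the unit round metric. Then, for any metric on $W$,
\[ \int_W|F_A|^2\geq\Theta_j-\nu. \]
If $A|_{\partial W}$ is $\nu'$-close in $C^1$ to the unexpected flat connection, the bound improves to $\Theta_j+\frac16-\nu$.
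\end{lemma}
\begin{proof}
We may assume that the energy is finite. It is at least $|\int_W\Delta(A)|$. By Uhlenbeck compactness \cite{Uhl82}, a connection over a closed 3-manifold whose curvature is small in $L^2$ has Chern--Simons invariant close to that of a flat connection. Around each puncture there are arbitrarily small spheres on which the scale-invariant $L^2$-norm of the curvature is arbitrarily small. So the punctures change $\int_W\Delta(A)$ only by integers.

Consequently $\int_W\Delta(A)$ is close, modulo $\ZZ$, to its value for a smooth connection which is flat on $\partial W$. Maps $\RR\PP^3\to\PU(3)$ lift to $\SU(3)$. This value therefore depends only on the flat connection and on $k_j$ modulo $3$. Up to dualising, all cases are represented by sums of line bundles:
\[
\begin{array}{c|c|c|c}
k_j\bmod3&\text{holonomy}&\text{model}&\int_W\Delta\\\hline
0&\text{expected}&\cO^3&0\\
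0&\text{unexpected}&\cO(1)\oplus\cO(-1)\oplus\cO&1/2\\
\pm1&\text{expected}&\cO(1)\oplus\cO^2&1/6\\
\pm1&\text{unexpected}&\cO(1)^2\oplus\cO(-1)&2/3
\end{array}
\]
The distances of these values from $\ZZ$ are $0,\frac12,\frac16,\frac13$, which gives both claims.
\end{proof}

\begin{proposition}\label{prop:bulk}
Let $\varepsilon_n\to0$ and $T_n\geq T_0(\varepsilon_n)$, and let $(A_n,P_n)\in\Mbar(E,\phi_{\varepsilon_n,T_n})$. Then the following hold.
\begin{enumerate}
\item For every $\delta>0$ and large $n$, outside $N(\delta)$ the current $P_n$ vanishes and $A_n$ is gauge equivalent to a smooth connection $V+a_n$. Here $a_n\to0$ uniformly with all derivatives.
\item $\Theta_j(V)=\Theta_j(V')$ for every $j$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1:} \emph{The neck.}

Let $f$ be a function on $[\delta,2T_n-\delta]\times T^2$ with $0\leq f\leq1$, which may depend on $n$. Forms of top degree pulled back from the base are closed, and $\Delta(E)$ equals $\frac83$ on a K3 fibre. Hence the push-forward of $\cT_n\res\vol_3$ to the base is $\frac83\vol_3$.

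Let $F_n'$ be $F_{A_n}$ minus its component in $\Lambda^-T^*S$. Put $e_n(t)=C\sup|\phi_{\varepsilon_n,T_n}-\phi_0|$, where the supremum is over $\{t\}\times T^2\times S$. Pointwise linear algebra gives
\[ (1+e_n)\mu_n\geq\cT_n\res\vol_3+|F_n'|^2\vol. \]
By Proposition~\ref{prop:metrics} and \eqref{eq:T0}, both $\sup e_n$ and $\int e_n\diff t$ over $[\delta,2T_n-\delta]$ tend to zero. Testing against $f/(1+e_n)$ yields
\begin{equation}\label{eq:neck}
\mu_n(f)\geq\tfrac83\int f\vol_3+\tfrac12\int f|F_n'|^2-o(1).
\end{equation}

\textbf{Step 2:} \emph{The tubes.}

Almost every slice $W_y(\delta)$ meets the singular set of $A_n$ in finitely many points. Fix $\nu>0$, and take $\delta'\ll\delta$ and $n$ large. If the energy of $A_n$ on the slice is at most one, there is a radius $r\in[\delta',\delta]$ with
\[ r\int_{\partial W_y(r)}\big|F_{A_n}|_{W_y}\big|^2\leq\frac C{\log(\delta/\delta')}. \]
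Lemma~\ref{lem:slice} applies to $W_y(r)$. So in any case the energy on the slice is at least $\Theta_j-\nu$. The coarea formula and Proposition~\ref{prop:metrics} give
\begin{equation}\label{eq:tube}
\liminf_n\mu_n(N_j(\delta))\geq(1-C\delta)\Theta_j\vol(Q_j).
\end{equation}

\textbf{Step 3:} \emph{No energy is left.}

The regions in Steps 1 and 2 are disjoint. By Lemma~\ref{lem:total}, the topological terms in \eqref{eq:neck} for $f=1$ and in \eqref{eq:tube} add up to $\mu_n(Y)$, up to an error of at most $C\delta+o(1)$. This holds for all small $\delta$. Using it also for radii smaller than a given $\delta$, we conclude:
\begin{enumerate}
\item[(a)] $\int f|F_n'|^2\to0$ and $\mu_n(f)-\frac83\int f\vol_3\to0$, for $f$ as in Step~1;
\item[(b)] $\limsup_n\mu_n(\{t<\delta\}\setminus N(\delta'))\leq C\delta$ for all $\delta'<\delta$, and likewise at the other end;
\item[(c)] $\limsup_n\mu_n(N_j(\delta))\leq\Theta_j\vol(Q_j)+C\delta$.
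\end{enumerate}

\textbf{Step 4:} \emph{The limits.}

Choose arbitrary base points outside $N(\delta)$ and apply Proposition~\ref{prop:compactness}. The limit space is $\RR\times T^2\times S$, or the smooth part of its quotient by $\sigma_\pm$. By (a), the curvature of $A_\infty$ lies in $\Lambda^-T^*S$. Almost every K3 fibre meets $\Sigma$ in a finite set and has energy at most $\frac83$. By Uhlenbeck's removable singularity theorem and Lemma~\ref{lem:Mukai}, the restriction of $A_\infty$ to such a fibre is isomorphic to $V$. Thus $\mu\geq|F_V|^2\vol$, and (a) and (b) force equality. Hence $\Sigma$ is empty.

On each complete fibre the isomorphism of $A_\infty$ with $V$ is unique. Since the mixed curvature vanishes, these isomorphisms are preserved by horizontal parallel transport. They form a parallel isomorphism, which extends over the remaining fibres and is $\sigma_\pm$-equivariant by uniqueness. So every limit is $V$.

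As the base points were arbitrary, $A_n$ is locally close to $V$ modulo gauge, uniformly outside $N(\delta)$. Over $1\leq t\leq2T_n-1$ we put $A_n$ in Coulomb gauge relative to $V$ on each K3 fibre. This gauge is unique because $V$ has trivial stabiliser, and so it is globally defined. For the same reason it agrees asymptotically with the gauges at the two ends, and can be patched to them. This proves the first statement.

\textbf{Step 5:} \emph{The isotropy.}

Suppose that $\Theta_j(V)\neq\Theta_j$. For small $\delta$ the restriction of $V$ to each $\partial W_y(\delta)$ is close to the unexpected flat connection. By Step~4 the same holds for $A_n$ when $n$ is large. Then Lemma~\ref{lem:slice} improves $\Theta_j$ in \eqref{eq:tube} to $\Theta_j+\frac1{12}$, which contradicts (c).
\end{proof}

\section{The moduli space}\label{sec:moduli}

\begin{theorem}\label{thm:moduli}
Suppose that Assumption~\ref{ass:K3} holds, and that $V$ is a spherical instanton with invariant first Chern class.
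\begin{enumerate}
\item For every sufficiently small $\varepsilon$ there is a $T_1(\varepsilon)$ such that $\Mbar(E_V,\phi_{\varepsilon,T})=\{(B_T,0)\}$ for all $T\geq T_1(\varepsilon)$.
\item Let $E$ be adapted to gluing data $V'$ with $\Theta_j(V')\neq\Theta_j(V)$ for some $j$. Then $\Mbar(E,\phi_{\varepsilon,T})$ is empty for all sufficiently small $\varepsilon$ and all $T\geq T_0(\varepsilon)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The second statement follows at once from Proposition~\ref{prop:bulk}. We prove the first.

The form $\omega_+$ is anti-invariant under $\tau_-$, so it restricts to zero on the fixed set of $\tau_-$. Its class therefore has an anti-invariant representative $\eta'$ which vanishes near that set. Choose such a representative for $\omega_-$ as well. Fix $\delta$ so small that these forms vanish on the respective tubes of radius $2\delta$.

By Proposition~\ref{prop:bulk}, the following holds for all sufficiently small $\varepsilon$ and all $T\geq T_0(\varepsilon)$. Outside $N(\delta)$, every ideal instanton of type $E_V$ is a smooth connection $V+a$ with $\|a\|_{C^{1,\alpha}}\leq\nu_0$, in fibrewise Coulomb gauge along the neck. Fix such an $\varepsilon$. Let $T_n\to\infty$ and $(A_n,P_n)\in\Mbar(E_V,\phi_{\varepsilon,T_n})$. It suffices to show that $(A_n,P_n)=(B_{T_n},0)$ for infinitely many $n$.

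\textbf{Step 1:} \emph{A relative Chern--Weil formula.}

By Proposition~\ref{prop:gluing}, every limit of $A_n$ over $\RR\times T^2\times S$ is $V$. Hence
\begin{equation}\label{eq:decay}
\lim_{t_0\to\infty}\limsup_{n\to\infty}\|a_n\|_{C^k(\{t_0\leq t\leq2T_n-t_0\})}=0\qquad\text{for all }k.
\end{equation}
Outside $N(\delta)$, both $A_n$ and $\tilde B_{T_n}$ are connections on $V$. Let $A_n'$ equal $A_n$ near $N(\delta)$, equal $\tilde B_{T_n}$ outside $N(2\delta)$, and interpolate in between. Then
\[ \Delta(A_n')+P_n-\Delta(\tilde B_{T_n})=\cZ_n^++\cZ_n^-, \]
where $\cZ_n^\pm$ is supported in the tubes of the corresponding half. The left-hand side differs from $\cT_n-\Delta(\tilde B_{T_n})$ by the differential of the smooth Chern--Simons form of the pair $(A_n,A_n')$. Therefore each $\cZ_n^\pm$ is closed, and
\begin{equation}\label{eq:null}
[\cZ_n^+]+[\cZ_n^-]=0\in H_3(Y,\RR).
\end{equation}

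By Lemma~\ref{lem:total} and the argument for \eqref{eq:neck}, the energy at bounded distance from either end is bounded. Apply Proposition~\ref{prop:compactness} on $S^1\times X_+$ to obtain $A_\infty$, $\cT$ and a set $\Sigma$, which is compact because it lies in the closure of $N(\delta)$. Let $\chi_{t_0}$ be a cut-off function in $t$ which decreases from $1$ to $0$ over $[t_0,t_0+1]$. By \eqref{eq:decay} the Chern--Simons form is small there. For every bounded closed 3-form $\xi$ on $S^1\times X_+$, Stokes' theorem gives
\begin{equation}\label{eq:relative}
\lim_{t_0\to\infty}\big(\cT-\Delta(B_+)\big)(\chi_{t_0}\xi)=\lim_{n\to\infty}\cZ_n^+(\xi).
\end{equation}

The right-hand side vanishes for two choices of $\xi$. The first is $\xi=\re\Omega$. Indeed, the tubes retract onto $S^1\times D$, and $\Omega$ restricts to zero on the complex surface $D$. So $\re\Omega$ is exact on the tubes.

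The second is $\xi=\diff\theta_+\wedge\eta$. Along the neck, $\eta$ is pulled back from $S$ and is cohomologous to $\eta'$. We can therefore interpolate, through closed forms, from $\xi$ to the $\sigma_-$-invariant form $\diff\theta_+\wedge\eta'$. This gives a closed form on $Y$ which equals $\xi$ on the support of $\cZ_n^+$ and vanishes on that of $\cZ_n^-$. By \eqref{eq:null}, $\cZ_n^+(\xi)=0$.

\textbf{Step 2:} \emph{The limit is holomorphic.}

Lemma~\ref{lem:identities} with $v=\partial_\theta$ passes to the limit and gives $\cT\res\re\Omega\geq2|i_{\partial_\theta}F_{A_\infty}|^2\vol$. On the other hand $\Delta(B_+)\wedge\re\Omega=0$. So \eqref{eq:relative} shows that
\begin{equation}\label{eq:invariant}
\cT\res\re\Omega=0\qquad\text{and}\qquad i_{\partial_\theta}F_{A_\infty}=0.
\end{equation}
The restrictions $A_\theta$ of $A_\infty$ to $\{\theta\}\times X$ are thus HYM. They are gauge equivalent to each other outside the projection of $\Sigma$ to $X$, which is a compact null set.

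Fix $\theta$ such that $\Sigma\cap(\{\theta\}\times X)$ has finite $\cH^2$-measure and $A_\theta$ has locally finite energy. Almost every $\theta$ has these properties. Lift $A_\theta$ to a unitary connection which induces a Chern connection on $\det\cE$. We use the theorem of Bando and Siu \cite[Theorem~2]{BS94}: an HYM bundle of locally finite energy, defined outside a closed set of locally finite Hausdorff measure in real codimension four, extends to a reflexive sheaf, and the connection is smooth wherever that sheaf is locally free. We obtain a reflexive sheaf $\cF$ on $X$ with $\det\cF\cong\det\cE$, and $A_\theta$ is smooth outside a finite set.

The current $\Delta(A_\theta)$ is closed, because its boundary is a flat 1-chain with finite support. The same holds for $\Delta(A_\infty)$, which agrees almost everywhere with its pullback.

By \eqref{eq:decay}, $A_\theta$ converges to $V$ along the end. By \eqref{eq:acyclic}, the restriction of $\cF$ to a distant K3 fibre is isomorphic to $V$. The isomorphism is unique up to scale, and projectively it tends to the identity. Holomorphic line bundles on a punctured disc are trivial, so $\cF$ extends to $Z$ as in Proposition~\ref{prop:sheaves}. Cutting off $A_\theta-V$ far out gives a connection on this extension, away from finitely many points, and removing these points does not change $H^4(Z,\RR)$. As $\Delta(V)\wedge\eta=0$ along the end, we find
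\begin{equation}\label{eq:CW}
\Delta(\cF)\cdot[\eta]=\lim_{t_0\to\infty}\int_X\chi_{t_0}\Delta(A_\theta)\wedge\eta.
\end{equation}
The same formula holds for $\cE$ and $B_+$.

\textbf{Step 3:} \emph{The limit is $B_+$.}

The current $\cD_+=\cT-\Delta(A_\infty)$ is closed, has finite mass, and is supported in a set of finite $\cH^3$-measure. It is therefore rectifiable, with real multiplicities \cite[Theorem~8.7]{AK00}. Lemma~\ref{lem:identities} and \eqref{eq:invariant} give
\[ \cD_+\res\phi\geq0,\qquad\cD_+\res i_v\psi=0\ \text{ for all }v,\qquad\cD_+\res\re\Omega=0. \]
By the first two relations its oriented tangent planes are associative. By the third they contain $\partial_\theta$. Each is thus the product of $\RR\partial_\theta$ with a complex line, and so $\cD_+(\diff\theta\wedge\eta)\geq0$. Now \eqref{eq:relative} and \eqref{eq:CW} give
\[ 2\pi\big(\Delta(\cF)-\Delta(\cE)\big)\cdot[\eta]+\cD_+(\diff\theta\wedge\eta)=0. \]
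Proposition~\ref{prop:sheaves} implies $\cF|_X\cong\cE|_X$. In particular, $A_\theta$ is smooth.

The isomorphism induces a holomorphic section of the HYM bundle $\Hom(\End\,\cE,\End\,\cF)$. By the uniqueness on the K3 fibres noted in Step~2, this section is bounded and asymptotically unitary. Its squared norm is subharmonic, and bounded subharmonic functions on an asymptotically cylindrical manifold are constant. So the section is parallel and unitary, and $A_\theta$ is gauge equivalent to $B_+$.

\textbf{Step 4:} \emph{There are no bubbles.}

Pass to a further subsequence and repeat the argument on the other half. We now have $\cT-\Delta(B_\pm)=\cD_\pm$ on the two halves. Apply \eqref{eq:relative} to the $\G_2$-structure of $S^1\times X_\pm$, which agrees with the closed form $\tilde\phi_{\varepsilon,T_n}$ on the tubes. By \eqref{eq:null}, the masses of $\cD_+$ and $\cD_-$ add up to
\[ \lim_n(\cZ_n^++\cZ_n^-)(\tilde\phi_{\varepsilon,T_n})=0. \]
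So the limiting energy measures are $|F_{B_\pm}|^2\vol$, and $\Sigma$ is empty on both halves. Hence $P_n=0$ and $A_n$ is smooth for large $n$.

The monodromy of $A_\infty$ around $S^1$ is an automorphism of the $\PU(3)$-connection $B_\pm$, and is therefore trivial. Thus $A_n$ converges to $B_\pm$ modulo gauge on compact subsets of $S^1\times X_\pm$. Since $V$ has trivial stabiliser, these gauges can be patched with the one in \eqref{eq:decay} so that $\|A_n-\tilde B_{T_n}\|_{C^{1,\alpha}(Y)}\to0$. Proposition~\ref{prop:gluing} now shows that $A_n$ is gauge equivalent to $B_{T_n}$ for large $n$.
\end{proof}

\section{An example}\label{sec:example}

\subsection{A path of K3 surfaces}

Consider the real curves $(y-x)(x^2+1)=0$ and $(xy+1)(y^2+1)=0$ in $\PP^1\times\PP^1$. They have bidegrees $(3,1)$ and $(1,3)$, and no real point in common. A generic small real perturbation gives two smooth real curves which meet transversally in five pairs of conjugate points. Blow up these ten points to obtain a surface $R$. The proper transforms of the two curves are disjoint, and their sum lies in $|-2K_R|$. The double cover $S\to R$ branched along them is therefore a K3 surface. Its complex structure will be $I_+$.

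Let $\tau_+$ be the covering involution, with fixed curves $C_1$ and $C_2$. Complex conjugation lifts to an anti-holomorphic involution $\tau_-$ of $S$. We choose the sign of the equation of the branch curve so that $\tau_-$ has fixed points. Choose a holomorphic symplectic form $\Omega_S$ with $\tau_-^*\Omega_S=\overline\Omega_S$. It satisfies $\tau_+^*\Omega_S=-\Omega_S$.

Denote by $h_1,h_2$ the pullbacks to $S$ of the two rulings. For $i=1,\dots,5$, denote by $e_i,\bar e_i$ the pullbacks of the conjugate pairs of exceptional classes. Then $h_1\cdot h_2=2$ and $e_i^2=\bar e_i^2=-2$, and all other products vanish. With a suitable numbering,
\[ 2C_1=h_1+3h_2-\sum(e_i+\bar e_i),\qquad2C_2=3h_1+h_2-\sum(e_i+\bar e_i). \]
All of these classes are fixed by $\tau_+$, while $\tau_-^*h_i=-h_i$ and $\tau_-^*e_i=-\bar e_i$.

For a fixed small $a>0$ and all $|s|\leq\frac12$, the class
\[ \kappa_s=(1+s)h_1+(1-s)h_2-a\sum(e_i+\bar e_i) \]
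is K\"ahler. Let $\omega_+(s)$ be its Ricci-flat representative. Let $\omega_-(s)+i\omega_3(s)$ be the positive multiple of $\Omega_S$ which completes it to a hyperk\"ahler triple. Since $\tau_\pm^*\kappa_s=\pm\kappa_s$, the uniqueness in Yau's theorem shows that both involutions are isometries. Hence Assumption~\ref{ass:K3} holds for every $s$.

\subsection{Two spherical instantons}

Let $\cL_1,\cL_2$ be the holomorphic line bundles with the integral classes
\begin{align*}
\ell_1&=C_1-2h_2+\sum e_i=\tfrac12\Big(h_1-h_2+\sum(e_i-\bar e_i)\Big),\\
\ell_2&=C_2-2h_1+\sum e_i=\tfrac12\Big(h_2-h_1+\sum(e_i-\bar e_i)\Big).
\end{align*}
These classes are fixed by $\tau_+$ and exchanged by $\tau_-$. They satisfy
\begin{gather*}
\ell_1^2=\ell_2^2=-6,\qquad\ell_1\cdot\ell_2=-4,\qquad\kappa_s\cdot\ell_1=-2s,\qquad\kappa_s\cdot\ell_2=2s,\\
(\ell_1\cdot C_1,\ell_1\cdot C_2)=(1,-1),\qquad(\ell_2\cdot C_1,\ell_2\cdot C_2)=(-1,1).
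\end{gather*}
A non-trivial line bundle of $\kappa_0$-degree zero has $h^0=h^2=0$. Riemann--Roch therefore gives $h^1(\cL_i^{\pm1})=1$. Since $(\ell_1-\ell_2)^2=-4$, it also shows that $\cL_1\otimes\cL_2^{-1}$ and its inverse have no cohomology.

Let $0\to\cL_1\to\mathcal W\to\cO\to0$ be the non-split extension. The map $\Ext^1(\cL_2,\mathcal W)\to\Ext^1(\cL_2,\cO)\cong\CC$ is an isomorphism, so there is a non-split extension
\[ 0\to\mathcal W\to V_+\to\cL_2\to0. \]
Thus $V_+$ has a filtration with graded pieces $\cL_1,\cO,\cL_2$, in which both extensions of neighbouring pieces are non-split. Define $V_-$ in the same way with $\cL_1$ and $\cL_2$ exchanged.

\begin{proposition}\label{prop:example}
Let $s_0>0$ be small.
\begin{enumerate}
\item $V_\pm$ is a spherical instanton for the hyperk\"ahler structure at $s=\pm s_0$. The class $c_1(V_+)=c_1(V_-)$ is invariant under $\tau_+$ and $\tau_-$.
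\item The isotropy of $\tau_+$ on $V_+$ is scalar along $C_2$ but not along $C_1$. On $V_-$ it is scalar along $C_1$ but not along $C_2$.
\end{enumerate}
\end{proposition}
\begin{proof}
We treat $V_+$; the case of $V_-$ is symmetric. The class $c_1=\ell_1+\ell_2$ is invariant and has degree zero for all $s$. Moreover, $\Delta=-4+\frac{20}3=\frac83$. By the Donaldson--Uhlenbeck--Yau theorem, it remains to prove $\kappa_{s_0}$-stability.

There is a $c>0$ such that every non-zero effective divisor has $\kappa_s$-degree at least $c$ for all $|s|\leq\frac12$. Let $2s_0<c$. A line bundle $\cN\subset V_+$ maps non-trivially to the top graded piece of the smallest step of the filtration which contains it. If this map is not an isomorphism, then $\deg\cN\leq2s_0-c<0$. If it is an isomorphism, the piece must be $\cL_1$, since otherwise one of the two extensions would split. In that case $\deg\cN=-2s_0<0$. The dual bundle has a filtration of the same kind, with pieces $\cL_2^{-1},\cO,\cL_1^{-1}$ of degrees $-2s_0,0,2s_0$. The same argument applied to the dual handles subsheaves of rank two. This proves the first statement.

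Let $\cL$ be one of the bundles $\cL_i^{\pm1}$, with a lift of $\tau_+$ which acts by the sign $\epsilon_m$ over $C_m$. The holomorphic Lefschetz formula gives
\[ -\tr\big(\tau_+|H^1(\cL)\big)=\sum_{m=1}^2\epsilon_m\Big(\frac{\cL\cdot C_m}2+\frac{1-g(C_m)}2+\frac{C_m^2}4\Big)=\frac12\sum_{m=1}^2\epsilon_m\,\cL\cdot C_m. \]
Choose the lift for which $\tau_+$ acts trivially on the line $H^1(\cL)$. Then $(\epsilon_1,\epsilon_2)=(-,+)$ for $\cL_1$ and $\cL_2^{-1}$, whereas $(\epsilon_1,\epsilon_2)=(+,-)$ for $\cL_2$ and $\cL_1^{-1}$.

The extension classes of $V_+$ lie in $H^1(\cL_1)$ and $H^1(\cL_2^{-1})$. With these lifts, and the trivial lift on $\cO$, they are invariant. So $\tau_+$ lifts to $V_+$ with eigenvalues $(-,+,-)$ over $C_1$ and $(+,+,+)$ over $C_2$. As $V_+$ is simple, this lift agrees up to sign with the unitary one. For $V_-$ the classes lie in $H^1(\cL_2)$ and $H^1(\cL_1^{-1})$, and the eigenvalues are $(+,+,+)$ over $C_1$ and $(-,+,-)$ over $C_2$.
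\end{proof}

\subsection{Crossing the wall}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Apply Section~\ref{subsec:manifolds} to the family of hyperk\"ahler structures with $s\in[-s_0,s_0]$. The involutions do not depend on $s$. The resolutions therefore form a smooth fibre bundle over the interval, which is canonically trivial outside the tubes. Extend this trivialisation over the tubes, and so identify all fibres with one manifold $Y$.

Let $E$ be the bundle $E_{V_+}$ constructed at $s=s_0$. The smooth bundle $V_+$, with its involutions and its connection, is a set of gluing data at $s=-s_0$ as well. Being adapted is a homotopy-invariant condition, so $E$ is still adapted to $V_+$ there.

Choose $\varepsilon$ small and then $T$ large. Proposition~\ref{prop:metrics} and Theorem~\ref{thm:TCS} give a continuous path of torsion-free $\G_2$-structures $\phi_{\varepsilon,T}(s)$ on $Y$, each with holonomy $\G_2$. At $s=s_0$, the first part of Theorem~\ref{thm:moduli} with $V=V_+$ shows that $\Mbar(E,\phi_{\varepsilon,T}(s_0))$ is a single smooth instanton on $E$. It is irreducible and unobstructed by Proposition~\ref{prop:gluing}.

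At $s=-s_0$ we take $V=V_-$ and $V'=V_+$. By Proposition~\ref{prop:example}, along the strata $S^1\times C_2$ we have $\Theta_j(V')=0$ and $\Theta_j(V)=\frac16$. The second part of Theorem~\ref{thm:moduli} shows that $\Mbar(E,\phi_{\varepsilon,T}(-s_0))$ is empty. Rescaling the parameter $s$ completes the proof.
\end{proof}

\begin{remark}
The proof does not examine the moduli space near $s=0$, and the following picture is only heuristic. At $s=0$ the instanton over $S$ degenerates to $(\cL_1\oplus\cL_2)\oplus\cO$. Twisting $\cL_1$ and $\cL_2$ by opposite flat connections in the direction of $\theta_+$ gives a circle of reducible instantons over $Y_0$, which exists only on the wall. We expect the instanton of Theorem~\ref{thm:A} to disappear into the corresponding circle over $Y$. Since that circle is absent on both sides of the wall, nothing remains there to which a counter-term could be attached.
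\end{remark}

\begin{thebibliography}{MNS21}
\small
\bibitem[AK00]{AK00} L.~Ambrosio and B.~Kirchheim. Currents in metric spaces. \emph{Acta Math.} 185 (2000).
\bibitem[BS94]{BS94} S.~Bando and Y.-T.~Siu. Stable sheaves and Einstein--Hermitian metrics. In \emph{Geometry and Analysis on Complex Manifolds}, World Scientific, 1994.
\bibitem[DS11]{DS11} S.~K.~Donaldson and E.~Segal. Gauge theory in higher dimensions, II. \emph{Surv. Differ. Geom.} 16 (2011).
\bibitem[DT98]{DT98} S.~K.~Donaldson and R.~P.~Thomas. Gauge theory in higher dimensions. In \emph{The Geometric Universe}, Oxford University Press, 1998.
\bibitem[DW19]{DW19} A.~Doan and T.~Walpuski. On counting associative submanifolds and Seiberg--Witten monopoles. \emph{Pure Appl. Math. Q.} 15 (2019).
\bibitem[Gut25]{Gut25} D.~Gutwein. A smooth family of $\G_2$-instantons over a generalised Kummer construction. arXiv:2507.00655.
\bibitem[HW15]{HW15} A.~Haydys and T.~Walpuski. A compactness theorem for the Seiberg--Witten equation with multiple spinors in dimension three. \emph{Geom. Funct. Anal.} 25 (2015).
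\bibitem[JK21]{JK21} D.~Joyce and S.~Karigiannis. A new construction of compact torsion-free $\G_2$-manifolds by gluing families of Eguchi--Hanson spaces. \emph{J. Differential Geom.} 117 (2021).
\bibitem[Joy00]{Joy00} D.~Joyce. \emph{Compact Manifolds with Special Holonomy}. Oxford University Press, 2000.
\bibitem[Joy18]{Joy18} D.~Joyce. Conjectures on counting associative 3-folds in $\G_2$-manifolds. \emph{Proc. Sympos. Pure Math.} 99 (2018). arXiv:1610.09836.
\bibitem[JW18]{JW18} A.~Jacob and T.~Walpuski. Hermitian Yang--Mills metrics on reflexive sheaves over asymptotically cylindrical K\"ahler manifolds. \emph{Comm. Partial Differential Equations} 43 (2018).
\bibitem[KL11]{KL11} A.~Kovalev and N.-H.~Lee. K3 surfaces with non-symplectic involution and compact irreducible $\G_2$-manifolds. \emph{Math. Proc. Cambridge Philos. Soc.} 151 (2011).
\bibitem[Kov03]{Kov03} A.~Kovalev. Twisted connected sums and special Riemannian holonomy. \emph{J. Reine Angew. Math.} 565 (2003).
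\bibitem[Kro91]{Kro91} P.~B.~Kronheimer. Instanton invariants and flat connections on the Kummer surface. \emph{Duke Math. J.} 64 (1991).
\bibitem[Lan23]{Lan23} T.~Langlais. Analysis and spectral theory of neck-stretching problems. arXiv:2301.03513.
\bibitem[Lan75]{Lan75} S.~G.~Langton. Valuative criteria for families of vector bundles on algebraic varieties. \emph{Ann. of Math.} 101 (1975).
\bibitem[MNS21]{MNS21} G.~Menet, J.~Nordstr\"om and H.~N.~S\'a Earp. Construction of $\G_2$-instantons via twisted connected sums. \emph{Math. Res. Lett.} 28 (2021).
\bibitem[Muk87]{Muk87} S.~Mukai. On the moduli space of bundles on K3 surfaces, I. In \emph{Vector Bundles on Algebraic Varieties}, Tata Institute, 1987.
\bibitem[Nor09]{Nor09} J.~Nordstr\"om. Deformations of glued $\G_2$-manifolds. \emph{Comm. Anal. Geom.} 17 (2009).
\bibitem[Pla22]{Pla22} D.~Platt. $\G_2$-instantons on resolutions of $\G_2$-orbifolds. arXiv:2208.10903.
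\bibitem[SE15]{SE15} H.~N.~S\'a Earp. $\G_2$-instantons over asymptotically cylindrical manifolds. \emph{Geom. Topol.} 19 (2015).
\bibitem[SEW15]{SEW15} H.~N.~S\'a Earp and T.~Walpuski. $\G_2$-instantons over twisted connected sums. \emph{Geom. Topol.} 19 (2015).
\bibitem[Tia00]{Tia00} G.~Tian. Gauge theory and calibrated geometry, I. \emph{Ann. of Math.} 151 (2000).
\bibitem[TT04]{TT04} T.~Tao and G.~Tian. A singularity removal theorem for Yang--Mills fields in higher dimensions. \emph{J. Amer. Math. Soc.} 17 (2004).
\bibitem[Uhl82]{Uhl82} K.~Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.} 83 (1982).
\bibitem[Wal13]{Wal13} T.~Walpuski. $\G_2$-instantons on generalised Kummer constructions. \emph{Geom. Topol.} 17 (2013).
\bibitem[Wal16]{Wal16} T.~Walpuski. $\G_2$-instantons over twisted connected sums: an example. \emph{Math. Res. Lett.} 23 (2016).
\bibitem[Wal17]{Wal17} T.~Walpuski. $\G_2$-instantons, associative submanifolds and Fueter sections. \emph{Comm. Anal. Geom.} 25 (2017).
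\bibitem[Wan20]{Wan20} Y.~Wang. Moduli spaces of $\G_2$ and $\textup{Spin}(7)$-instantons on product manifolds. \emph{Ann. Henri Poincar\'e} 21 (2020).
\end{thebibliography}

\end{document}
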